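\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\cT{\mathcal{T}}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}
\newenvironment{proof}{\rm\trivlist\item[\hskip\labelsep{\it Proof}:]}{\par\nopagebreak\hfill$\Box$\endtrivlist}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\rule{15cm}{1.5pt}\vspace{0.5cm}

{\Large\bf A Nash--Kuiper theorem for surfaces of positive\\[0.3cm] curvature in $\R^3$ with isolated singularities}

\vspace{0.3cm}\rule{15cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
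We prove that every short map into $\R^3$ from a closed oriented surface of positive curvature, with cone points of arbitrary angles, is a uniform limit of isometric immersions that are smooth outside a finite set. In particular, every spherical cone metric on a closed oriented surface of any genus is the intrinsic metric of a real analytic surface in $\R^3$ with finitely many isolated singularities. This answers a question of G\'alvez, Hauswirth and Mira, provided that singular points of cone angle $2\pi$ are allowed. We also show that the least number of singular points needed to place the surface inside a ball of radius $\ep$ has order $\ep^{-2}$.
\end{abstract}

\section{Introduction}

A smooth closed surface of positive curvature in $\R^3$ is a convex sphere, and its metric determines it up to congruence. In class $C^1$ the situation is the opposite one. By the theorem of Nash and Kuiper \cite{Nas,Kui}, every \emph{short} (i.e. $1$-Lipschitz) map from a closed oriented surface into $\R^3$ is a uniform limit of isometric immersions. The transition between the two behaviors is usually studied in the scale $C^{1,\alpha}$. There, flexibility persists for small $\alpha$, while ovaloids are rigid for $\alpha>2/3$; see \cite{CDS,Ina} and the references therein.

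Another way of weakening regularity is to keep the surface smooth except at finitely many points. G\'alvez, Hauswirth and Mira \cite{GHM} developed this point of view for surfaces of constant curvature $K>0$. They classified the isolated singularities of finite area, and described the closed convex examples. Since the equations involved are elliptic, one may expect this class to be nearly as rigid as the smooth one. We show that it is instead as flexible as the $C^1$ class (Theorem \ref{main}):

\begin{quote}
\emph{Let $g$ be a metric of positive curvature, possibly with cone points, on a closed oriented surface $M$. Then every short map $M\to\R^3$ is a uniform limit of maps that are $C^\infty$ isometric immersions outside a finite set. These maps are real analytic there if $g$ is.}
\end{quote}
We next discuss this result from three points of view.

\vspace{0.2cm}
\noindent{\bf 1. Realization of spherical cone metrics.} Problem 3 in \cite{GHM} asks whether every metric of curvature $1$ on $\S^2$ with finitely many cone points is the intrinsic metric of an immersed $K=1$ surface in $\R^3$. If all cone angles are less than $2\pi$, this follows from the theorems of Alexandrov and Pogorelov \cite{Pog}. Wei \cite{Wei1,Wei2} solved the case of two cone points, and classified the immersions of spherical footballs.

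We realize \emph{every} spherical cone metric, in every genus and for all cone angles (Corollary \ref{spherical}). Besides the given cone points, our surfaces have finitely many further singularities. These are immersed conical singularities in the sense of \cite{GHM}, and their angle is $2\pi$, so the metric does not detect them. We do not address the more restrictive question in which such points are forbidden.

\vspace{0.2cm}
\noindent{\bf 2. Flexibility with a small singular set.} The closest earlier result is the theorem of Burago and Zalgaller \cite{BuZa} on piecewise linear isometric immersions of polyhedral metrics. Their surfaces are singular along a graph. Our theorem shows that, in positive curvature, the singular set can be taken finite. For instance, the unit sphere minus finitely many points has real analytic isometric immersions into arbitrarily small balls. Self-intersections cannot be avoided, since punctured ovaloids are rigid among embeddings by a theorem of Greene and Wu \cite{GrWu}. Also, there are positively curved disks with no $C^2$ isometric immersion into $\R^3$ \cite{GrRo}; each of them admits a smooth one after finitely many points are removed (Corollary \ref{boundary}).

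\vspace{0.2cm}
\noindent{\bf 3. The number of singularities.} The construction is optimal up to a constant factor. In order to approximate within $\ep$ a constant map, or a strictly short immersion of a smooth surface, a number of singular points of order $\ep^{-2}$ is both necessary and sufficient (Theorem \ref{count}).

\vspace{0.2cm}

The proof rests on the following observation. A dihedral angle is only defined modulo $2\pi$, so every edge of a polyhedron can be regarded as convex if we let the unit normal turn around it far enough. An obstacle problem for the Monge--Amp\`ere equation then replaces an arbitrary oriented polyhedron by a locally convex surface that spirals around the edges and is singular only at the vertices. A fixed point argument makes this surface exactly isometric to $(M,g)$, provided that the edge lengths of the polyhedron can be perturbed freely.

Section \ref{sec:pre} collects some facts on support functions and geodesic triangles. In Section \ref{sec:poly} we study the locally convex surfaces associated with a polyhedron, and in Section \ref{sec:fix} we carry out the fixed point argument. In Section \ref{sec:main} we construct the required polyhedra, prove the results stated above, and list two open problems.

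\section{Preliminaries}\label{sec:pre}

Throughout the paper, $M$ is a closed, connected, oriented surface.

\begin{defi}
A \emph{cone metric of positive curvature} on $M$ is a smooth Riemannian metric $g$ on $M\setminus Z$, with $Z$ finite and $\inf K>0$, such that around each point of $Z$
$$g=dr^2+r^2j(r,\varphi)^2d\varphi^2,\qquad \varphi\in\R/\Theta\Z,$$
for some angle $\Theta>0$ and some function $j=1+O(r^2)$ that is smooth up to $r=0$.

An \emph{isometric immersion with isolated singularities} is a continuous map $\psi:M\to\R^3$ that is a $C^\infty$ isometric immersion outside a finite set $V\supset Z$.
\end{defi}
The curvature of such a metric is bounded. The definition includes all smooth metrics of positive curvature. By \cite[Proposition 4]{Bry}, it also includes all conformal metrics of curvature $1$ with conical singularities.

We shall use Pogorelov's local regularity theorem \cite[Chapter II]{Pog}: \emph{an open piece of a convex surface whose intrinsic metric is $C^\infty$ (resp. analytic) and has positive curvature is a $C^\infty$ (resp. analytic) surface.}

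\subsection*{Support functions}

Let $\Sigma$ be a surface with a local isometry $N:\Sigma\to\S^2$ and area element $dA$. We call $h:\Sigma\to\R$ \emph{convex} if, locally, its $1$-homogeneous extension is a convex function. The gradient of this extension will be denoted by $X$. In a chart $N=(\xi,1)/\sqrt{1+|\xi|^2}$, the function $u=\sqrt{1+|\xi|^2}\,h$ is convex in the usual sense, and $X=(Du,\,u-\la\xi,Du\ra)$. If $Mu$ is the Monge--Amp\`ere measure of $u$, then $\mu_h=\sqrt{1+|\xi|^2}\,Mu$ does not depend on the chart.

When $u$ is $C^1$ and strictly convex, $X$ parametrizes the graph of $-u^*$, where $u^*$ is the Legendre transform. This is a $C^1$ convex surface with outer normal $N$. We need the following standard facts in dimension two, see \cite{Fig}.
\begin{enumerate}
\item $Mu$ is weakly continuous under locally uniform convergence, and the comparison principle holds. The Dirichlet problem on a disk is solvable for any finite measure and any continuous boundary data.
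\item If $Mu\geq c\,d\xi$ with $c>0$, then $u$ is strictly convex.
\item If $\mu_h=f\,dA$ with $f>0$ smooth, then $X$ is a smooth immersion of curvature $1/f$. If $f_k\to f$ smoothly and the corresponding functions $h_k$ converge uniformly, then they converge smoothly on compact sets.
\end{enumerate}
The next lemma is due to Alexandrov. We include its short proof.

\begin{lem}\label{edge}
Let $u$ be convex, with $Mu\leq C\,d\xi$. If the subdifferential $\partial u(\xi_0)$ contains a segment $I$, then $I\subset\partial u(\xi)$ for all $\xi$ in an open segment through $\xi_0$ orthogonal to $I$.
\end{lem}
\begin{proof}
We may assume that $\xi_0=0$, $u(0)=0$ and $I=[-a,a]\times\{0\}$, so that $u\geq a|\xi_1|$. By symmetry, it suffices to exclude that $u(0,\xi_2)>0$ for all $\xi_2>0$. Assume this, and let $u^*(x)$ be the maximum of $\la x,\xi\ra-u(\xi)$ over a small closed disk around $0$.

For $x\in Q_t=(-a/2,a/2)\times(0,t)$, any maximizer $\xi$ satisfies $0\leq u^*(x)\leq x_2\xi_2-u(\xi)/2$. Hence $\xi_2\geq0$, and $\xi\to0$ as $t\to0$. So $u^*=o(t)$ on $Q_t$. Since the maximizers are interior, $Mu^*\geq dx/C$ on $Q_t$. Comparison with a quadratic polynomial then shows that $u^*$ has oscillation at least $ct$ on $Q_t$, with $c>0$ independent of $t$. This is a contradiction.
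\end{proof}

We also need an obstacle problem of the type studied by Savin \cite{Sav}.

\begin{lem}\label{obst}
Let $D\subset\S^2$ be a disk of radius less than $\pi/2$. Let $h_0\in C(\overline D)$ be convex, let $f\geq0$ be bounded and measurable, and let $b\geq h_0$ be continuous on $\partial D$. There is a unique convex $h\in C(\overline D)$ with $h=b$ on $\partial D$ and
\begin{equation}\label{ob}
h\geq h_0,\qquad \mu_h\leq f\,dA,\qquad \mu_h=f\,dA\ \text{ on }\{h>h_0\}.
\end{equation}
It depends continuously on the data in the uniform norms. Moreover, if $h'\geq h_0$ is convex, $\mu_{h'}\leq f\,dA$, and $h'\geq h$ on the boundary of a subdomain, then $h'\geq h$ in that subdomain.
\end{lem}
\begin{proof}
On $\{h>h'\}$ we have $\mu_h=f\,dA\geq\mu_{h'}$. So the comparison principle gives the last assertion, and hence uniqueness.

In a chart, a convex function with given boundary values and bounded density lies between the solution with zero density and that solution plus a fixed quadratic polynomial vanishing on the boundary. Thus such functions are equicontinuous. By Schauder's theorem we can then solve $\mu_h=f\min\{1,k(h-h_0)^+\}\,dA$ with $h=b$ on $\partial D$. On $\{h<h_0\}$ we have $\mu_h=0\leq\mu_{h_0}$, so this set is empty. A limit as $k\to\infty$ satisfies \eqref{ob}. Continuous dependence follows from the same compactness and from uniqueness.
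\end{proof}

\subsection*{Geodesic triangles}

A Euclidean triangle will be called \emph{$\Lambda$-regular} if its side lengths lie in $[1/\Lambda,\Lambda]$ and its angles are at least $1/\Lambda$.

\begin{lem}\label{tri}
Let $T$ be a closed disk with a length metric inducing its topology. Assume that, away from two or three boundary points (the vertices), the metric is smooth, has geodesic boundary, and satisfies $0<K\leq\kappa$ and $\int K<2\pi$. Assume also that each vertex is cut off by arbitrarily short arcs converging to it. Then:
\begin{enumerate}
\item[(i)] $T$ is a ${\rm CAT}(\kappa)$ space.
\item[(ii)] Suppose that $T$ has the side lengths of a $\Lambda$-regular triangle, and that $\kappa$ is small in terms of $\Lambda$. Let $m$ be the midpoint of one side, called the \emph{base}. Then normal coordinates at $m$ define a homeomorphism $\zeta$ from $T$ onto a star-shaped region of the closed upper half-plane. The sides of $\zeta(T)$ are $O(\kappa)$-close in $C^1$ to those of a Euclidean triangle with the same side lengths.
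\end{enumerate}
\end{lem}
\begin{proof}
Cutting off the vertices and rounding the corners, we obtain smooth disks $T_k\subset T$ that converge to $T$ in the Gromov--Hausdorff sense. By \cite{ABB}, a smooth surface with boundary and $K\leq\kappa$ is locally ${\rm CAT}(\kappa)$. If $T_k$ were not ${\rm CAT}(\kappa)$, it would contain an isometrically embedded circle \cite[II.4.16]{BrHa}. This circle has non-positive geodesic curvature with respect to the disk it bounds, which contradicts the Gauss--Bonnet formula. Passing to the limit gives (i).

In (ii) the sides are shortest paths, and by comparison the angle at each vertex is less than $\pi$. So each vertex is cut off by arbitrarily short geodesics that miss it. By uniqueness of geodesics, no shortest path passes through a vertex. Hence the shortest paths from $m$ to the boundary points outside the base are Riemannian geodesics that meet $\partial T$ only at their ends. Distinct ones have distinct initial directions. Together with the base they cover $T$, since they provide a null-homotopy of $\partial T$. This gives $\zeta$.

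In polar coordinates the metric is $dr^2+J^2d\varphi^2$, where
\begin{equation}\label{jac}
J_{rr}+KJ=0,\qquad J(0,\varphi)=0,\qquad J_r(0,\varphi)=1.
\end{equation}
A unit speed geodesic making an angle $\omega$ with $\partial_r$ satisfies
\begin{equation}\label{geo}
r'=\cos\omega,\qquad\varphi'=\frac{\sin\omega}{J},\qquad\omega'=-\frac{J_r}{J}\sin\omega.
\end{equation}
Both $J/r$ and $J_r$ are $1+O(\kappa r^2)$. Thus $(\omega+\varphi)'=O(\kappa)$, and the last assertion follows.
\end{proof}

\section{Locally convex surfaces around a polyhedron}\label{sec:poly}

Let $\cT$ be a simplicial triangulation of $M$, with vertex set $V$ and edge set $E$. Let $p:V\to\R^3$ send each face $\Delta$ to a non-degenerate triangle $p(\Delta)$, with oriented unit normal $n_\Delta$. Let $e=ab$ be a positively oriented side of $\Delta$, and let $\Delta'$ be the other face containing $e$. A \emph{turning angle} at $e$ is a number $\theta_e$ such that the rotation of angle $\theta_e$ about $p_b-p_a$ takes $n_\Delta$ to $n_{\Delta'}$. It is defined modulo $2\pi$, and it does not change if $\Delta$ and $\Delta'$ are interchanged.

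\begin{defi}
A \emph{$\Lambda$-regular polyhedron} is a map $p$ as above, together with turning angles $\theta_e\in[2\pi,6\pi]$, such that all triangles $p(\Delta)$ are $\Lambda$-regular and all vertices have degree at most $\Lambda$.
\end{defi}
No convexity or embeddedness is assumed. We let $\Pi$ be the abstract polyhedral surface obtained by gluing the triangles $p(\Delta)$, and extend $p$ to a map $\Pi\to\R^3$. In this section and the next, $C$ denotes constants that depend only on $\Lambda$. A number $\delta>0$ is taken small in terms of $\Lambda$, and then $\kappa>0$ is taken small in terms of $\Lambda$ and $\delta$.

\subsection*{The spherical image}

For each edge $e$, let $\Gamma_e$ be the geodesic of $\S^2$ obtained by rotating $n_\Delta$ about $p_b-p_a$ through the angles $\vartheta\in[0,\theta_e]$. At each of its two ends it points along the outer conormal of the corresponding triangle. We regard the union of these arcs as an abstract graph $\Gamma$, dual to $\cT$. Two arcs meeting at a node make an angle between $2/\Lambda$ and $\pi-1/\Lambda$.

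We thicken $\Gamma$ as follows. Take an open disk of radius $1/10$ around each node. On each $\Gamma_e$ take a large number, depending only on $\Lambda$, of equally spaced points from $\vartheta=1/10$ to $\vartheta=\theta_e-1/10$. Around them take disks whose radius is $2/3$ of the spacing. Glue \emph{consecutive} disks along their intersections, and make no other identification. The result is a surface $\Sigma=\bigcup_jD_j$ containing $\Gamma$, with a local isometry $N:\Sigma\to\S^2$. No point lies in three disks. When $p$ varies, we identify each $D_j$ continuously with a fixed disk.

Define $h_0=\max_v\la p_v,N\ra$. Here $v$ runs over the vertices of $\Delta$ on the disk around $n_\Delta$, and over the ends of $e$ on the disks along $\Gamma_e$. These definitions agree on the overlaps, so $h_0$ is a convex function on $\Sigma$. The set $\Sigma\setminus\Gamma$ consists of one annulus $\Sigma_v$ for each $v\in V$, and $h_0=\la p_v,N\ra$ on $\Sigma_v$. Let $\Gamma^\delta$ be the closed $\delta$-neighborhood of $\Gamma$.

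Take a smooth conjugation invariant probability measure on $SO(3)$, supported on the rotations of angle less than $\delta$. Its mean is $cI$, with $c=1-O(\delta^2)$. Let $h_1$ be $1/c$ times the average of the functions $h_0\circ R$ for this measure. Then $h_1$ is smooth and convex and, by Jensen's inequality,
\begin{equation}\label{bar}
h_0\leq h_1\leq h_0+C\delta,\qquad h_1=h_0\ \text{ outside }\Gamma^\delta,\qquad\mu_{h_1}\leq f_-\,dA,
\end{equation}
where $f_-=1/\kappa$ and $\kappa$ is small enough. Fix any $f_+\geq f_-$. None of our constants $C$ will depend on $f_+$.

\begin{defi}\label{sol}
A \emph{solution} is a convex function $h$ on $\Sigma$ such that $h_0\leq h\leq h_1$, $\mu_h\leq f_+\,dA$, and $\mu_h\geq f_-\,dA$ on $\Omega=\{h>h_0\}$. It is \emph{smooth} if $\mu_h$ has a smooth density on $\Omega$.
\end{defi}
Uniform limits of solutions are solutions. Existence will be proved in Section \ref{sec:fix}.

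\begin{pro}\label{top}
Every solution is $C^1$ on $\Sigma$, and $\Omega$ is homeomorphic to $M\setminus V$. The map $X$ extends continuously to the closed surface $S=\Omega\cup V$, with $X(v)=p_v$.
\end{pro}
\begin{proof}
The points where $h$ is not differentiable lie in the compact set $\Gamma^\delta$. If there were one, Lemma \ref{edge} and the closedness of the subdifferential would give a complete geodesic of $\Sigma$ contained in $\Gamma^\delta$. This is impossible, because $\Gamma$ turns by at least $1/\Lambda$ at each node. So $h$ is $C^1$. Since $h\geq h_0$ and $h_0$ is not differentiable on $\Gamma$, we get $\Gamma\subset\Omega$.

Foliate a collar of $\Gamma$ in $\Sigma_v$ by short geodesic segments that start on $\Gamma$ and end outside $\Gamma^\delta$, and are orthogonal to $\Gamma$ away from the nodes. On each segment, $h-h_0$ is, up to a positive factor, a non-negative convex function of one variable. It is positive at the start and vanishes near the end. Hence $\Omega$ meets the segment in an initial interval. So $\Omega$ is homeomorphic to an open regular neighborhood of the dual graph, that is, to $M\setminus V$. Finally, $X$ is continuous on $\Sigma$, and $X=p_v$ on $\Sigma_v\setminus\Omega$.
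\end{proof}

The cross-cuts $\vartheta=\theta_e/2$ of $\Omega$ are the edges of a triangulation of $S$, which we identify with $\cT$.

\subsection*{The intrinsic geometry}

Let $h$ be a smooth solution. Then $X$ is a smooth immersion of $\Omega$ with $0<K\leq\kappa$. We measure lengths in $S$ by means of $X$, and denote the resulting distance by $d$.

Fix a small $\rho=\rho(\Lambda)>0$, before choosing $\delta$. For $e=ab$, let $U_e\subset\Pi$ be the closed $\rho$-neighborhood of $e$. For small $\rho$, the set $U_e$ lies in the union of the open stars of $a$ and $b$. Moreover $e$ is the only shortest path from $a$ to $b$ in $U_e$, because any such path crosses the perpendicular bisector of $e$ inside one of the two adjacent faces.

\begin{lem}\label{proj}
There is a continuous map $\varpi:S\to\Pi$ with the following properties.
\begin{enumerate}
\item[(i)] It does not increase lengths, it sends each closed cell of $\cT$ into the corresponding cell, and $|X-p\circ\varpi|\leq C\sqrt\delta$.
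\item[(ii)] If $\varpi(x)$ is within $\rho$ of a vertex $a$, then $d(x,a)\leq2|X(x)-p_a|$. Moreover, $a$ is surrounded by arbitrarily short Jordan curves converging to it.
\item[(iii)] The ends of $e=ab$ are joined in $\varpi^{-1}(U_e)$ by a path of length at most $|p_a-p_b|+C\sqrt\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
On the band $\pi/2\leq\vartheta\leq\theta_e-\pi/2$, let $\varpi(x)$ be the point of the segment $p(e)$ nearest to $X(x)$. On the remaining piece around $n_\Delta$, let it be the nearest point of the triangle $p(\Delta)$.

We check that the two definitions agree on the cross-cut $\vartheta=\pi/2$. There, $N$ is a positive multiple of the outer conormal $\nu$ of $p(\Delta)$ plus a multiple of $p_b-p_a$. By convexity, $\la X,p_b-p_a\ra$ is monotone along the cross-cut, and $X$ goes from $p_a$ to $p_b$. So the orthogonal projection $y$ of $X$ onto the line of $p(e)$ lies in $p(e)$. Now $\la X-y,N\ra\geq h-h_0\geq0$ gives $\la X-y,\nu\ra\geq0$. Hence $y$ is also the nearest point of $p(\Delta)$. The same holds for $\vartheta=\theta_e-\pi/2$. This gives the first two assertions of (i).

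For $x\in\Omega$, let $V_x$ be the set of those $v$ such that $\Sigma_v$ meets the $\sqrt\delta$-disk around $x$. At the points $x'$ of this disk,
$$\la X(x),N(x')\ra\leq h(x')\leq\max_{v\in V_x}\la p_v,N(x')\ra+C\delta.$$
Also $0\leq\la X(x)-p_v,N(x)\ra\leq C\sqrt\delta$ for $v\in V_x$. Subtracting, we get $\la X(x),w\ra\leq\max_{V_x}\la p_v,w\ra+C\sqrt\delta$ for all unit vectors $w\perp N(x)$. So $X(x)$ is within $C\sqrt\delta$ of the convex hull of $p(V_x)$. This proves (i).

Suppose now that $\varpi(x)$ lies in the star of $a$, at distance at least $\rho$ from its boundary. By what we just proved, $a\in V_x$. So there is $x'\in\Sigma_a\setminus\Omega$ within $C\sqrt\delta$ of $x$, and $\la X(x)-p_a,N(x')\ra\leq0$. Writing $r_a=|X-p_a|$, we obtain at $x$
$$0<\la X-p_a,N\ra\leq C\sqrt\delta\,r_a,\qquad\text{and hence}\qquad|\nabla r_a|\geq1-C\delta.$$
A line of steepest descent of $r_a$ that remains in this region therefore reaches $a$, and has length at most $r_a(x)/(1-C\delta)$. If $\varpi(x)$ is within $\rho$ of $a$, the line does remain in the region, by (i). This gives the inequality in (ii).

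On each $\Omega\cap D_j$, the map $X$ is injective and takes values in the boundary of a convex set. So the part of the above region where $r_a<t$ has area at most $Ct^2$. By the coarea formula, $r_a$ has arbitrarily short level curves around $a$. This proves (ii).

For (iii), start at a point of the cross-cut $\vartheta=\theta_e/2$ that projects to the midpoint of $e$, and descend along $r_a$. After length $t$, the projection is within $t$ of the midpoint, and within $|p_a-p_b|/2-t+C\sqrt\delta$ of $a$. So it stays within $C\delta^{1/4}$ of the half of $e$ that ends at $a$, and the line reaches $a$. Doing the same with $r_b$ gives the path.
\end{proof}

In particular, $d$ is a length metric that induces the topology of $S$.

\begin{pro}\label{triang}
For each edge $e=ab$ there is a unique shortest path $\gamma_e$ from $a$ to $b$ in $\varpi^{-1}(U_e)$. Its interior is a geodesic of $\Omega$, and its length $\ell_e$ satisfies
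\begin{equation}\label{len}
0\leq\ell_e-|p_a-p_b|\leq C\sqrt\delta.
\end{equation}
These paths form a triangulation of $S$ isomorphic to $\cT$, whose faces $T_\Delta$ satisfy the hypotheses of Lemma \ref{tri}, with $2\Lambda$ in place of $\Lambda$.
\end{pro}
\begin{proof}
Shortest paths exist by compactness, and \eqref{len} follows from Lemma \ref{proj}. Since $\varpi\circ\gamma_e$ is almost minimizing in $U_e$, it is close to the arclength parametrization of $e$ when $\delta$ is small. This is uniform, because the possible sets $U_e$ form a compact family. So $\gamma_e$ avoids the boundary of $\varpi^{-1}(U_e)$ and the other vertices, and is a geodesic.

Two such paths, for different edges, could only meet at an interior point very close to a common end, where both are minimizing in $S$. Exchanging their initial pieces would produce a shortest path with a corner. So their interiors are disjoint. The same exchange shows that two distinct shortest paths for one edge have disjoint interiors.

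The union of the open stars in $S$ of the vertices of a simplex is an open disk containing no other vertex. Its total curvature is the area of its spherical image, counted with multiplicity, and so is at most $C\delta$. By Lemma \ref{proj}(i), two distinct shortest paths for $e$ would bound a bigon inside such a disk. By Lemmas \ref{proj}(ii) and \ref{tri}(i) the bigon would be ${\rm CAT}(\kappa)$, which is absurd for small $\kappa$. This proves uniqueness.

Likewise, the three paths of a face $\Delta$ bound a disk $T_\Delta$ that contains no other vertex and to which Lemma \ref{tri} applies. Any other path has an end outside $T_\Delta$, and so misses its interior. Hence the disks $T_\Delta$ have disjoint interiors, and there is one on each side of each $\gamma_e$. Their union meets $\Omega$ in an open and closed set, so it is all of $S$.
\end{proof}

Choose a base for each face, and let $\zeta_\Delta$ be the corresponding normal coordinates on $T_\Delta$.

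\begin{lem}\label{conv}
Consider a convergent sequence of $\Lambda$-regular polyhedra with the same $\cT$. Let $h_k$ be smooth solutions for them, converging uniformly to a solution $h$.
\begin{enumerate}
\item[(i)] If $x_k\in\Omega_k$ and $d_k(x_k,V)$ is bounded away from $0$, then a subsequence converges to some $x\in\Omega$. Near $x$, the surfaces $X_k$ are graphs over a fixed disk, and converge in $C^1$ to a convex surface.
\item[(ii)] Suppose that the densities converge smoothly on compact subsets of $\Omega$. Then the lengths $\ell_e$ converge to those of $h$. If $x$ is interior to $T_\Delta$, then $x\in T_\Delta^k$ for large $k$, and $\zeta^k_\Delta(x)\to\zeta_\Delta(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $h$ is $C^1$, we have $X_k\to X$ uniformly on $\Gamma^\delta$. If $x_k\to x\in\Sigma_v\setminus\Omega$, then $X_k(x_k)\to p_v$ and $\varpi_k(x_k)\to v$. By Lemma \ref{proj}(ii), $d_k(x_k,v)\to0$. So in (i) every limit point lies in $\Omega$. There $u$ is $C^1$ and strictly convex, and hence the Legendre transforms converge in $C^1$.

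In (ii), it follows from (i) that $\gamma^k_e$ subconverges to a geodesic from $a$ to $b$ in $\varpi^{-1}(U_e)$. Conversely, a long compact piece of $\gamma_e$ can be completed to a competitor for $\gamma_e^k$ by Lemma \ref{proj}(ii). So the limit is a shortest path, and equals $\gamma_e$.

Thus the midpoints of the bases converge, together with their tangent directions, and the exponential maps at them converge smoothly. A radial geodesic of $T_\Delta$ leaves the base transversally and meets no $\gamma_e$ before reaching the boundary of $T_\Delta$. This property is stable, as is a transversal arrival at another side, which identifies the face. The inverse function theorem now gives the last assertion.
\end{proof}

\section{From polyhedra to isometric immersions}\label{sec:fix}

Let $g$ be a cone metric of positive curvature on $M$. A \emph{$\Lambda$-regular geodesic realization} $q$ of $\cT$ is a triangulation of $M$ isomorphic to $\cT$, with geodesic edges, whose vertices $q_v$ include the cone points. We require each face $q(\Delta)$ to contain at most one cone point, to have area at most $\Lambda^2$, and to have the side lengths of a $\Lambda$-regular triangle.

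\begin{teo}\label{fix}
Given $\Lambda,\tau_0>0$, there is $\kappa>0$ with the following property. Let $g$ be a cone metric of positive curvature on $M$ with $K\leq\kappa$. Assume that there are a $\Lambda$-regular geodesic realization $q(\tau)$ of $\cT$ and a $\Lambda$-regular polyhedron $p(\tau)$, both depending continuously on $\tau\in[0,\tau_0]^E$, such that for each edge $e=ab$
\begin{equation}\label{match}
{\rm length}_g\,q(e)=|p_a-p_b|+\tau_e.
\end{equation}
Then, for some $\tau$, there is a continuous map $\psi:M\to\R^3$ with $\psi(q_v)=p_v$ for all $v$, which is a smooth isometric immersion away from the points $q_v$. It is analytic there if $g$ is.
\end{teo}
\begin{proof}
Take $\delta$ so small that the bound $\tau_1=C\sqrt\delta$ in \eqref{len} is at most $\tau_0$. Then take $\kappa$ as in Section \ref{sec:poly}, and put $f_+=1/\inf K$.

For each face choose a base that contains its cone point, if it has one. Let $R_\Delta$ be the image of $q(\Delta)$ in the normal coordinates of Lemma \ref{tri}. The cone points outside $q(\Delta)$ are at a distance from it bounded below in terms of $\Lambda$. Also, the geodesics from the midpoint of the base cross the other two sides transversally, so their short prolongations do not reach the ends of the base. Hence, for some $c=c(\Lambda)>0$, the exponential map at that midpoint defines a local diffeomorphism
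$$\mathcal{E}_\Delta:R_\Delta^+=(1+c)R_\Delta\cap\{0<\varphi<\pi\}\longrightarrow M\setminus Z.$$
If $\tau\in[0,\tau_1]^E$ and $h$ is a smooth solution for $p(\tau)$, then $\zeta_\Delta$ maps the interior of $T_\Delta$ into $R^+_\Delta$, by Lemma \ref{tri}. We look for a surface whose triangles have the side lengths of $q(\Delta)$ and have curvature $K\circ\mathcal{E}_\Delta\circ\zeta_\Delta$.

\vspace{0.2cm}
\noindent{\it Step 1: a fixed point problem.} Fix a small $\sigma>0$. The unknowns are:
\begin{itemize}
\item a vector $\tau\in[0,\tau_1]^E$, which determines $\Sigma$, $h_0$ and $h_1$;
\item a measurable function $f$ on the disjoint union of the disks $D_j$, with values in $[f_-,f_+]$;
\item functions $b_j:\partial D_j\to[0,1]$ with a fixed Lipschitz bound, specified below.
\end{itemize}
With the weak-$*$ topology for $f$ and the uniform one for $b=(b_j)$, they form a compact, convex, metrizable set $\mathcal{K}$.

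For $x\in\Sigma$, let $A_\sigma f(x)$ be the mean of $f$ over the points of all the disks that lie within $\sigma$ of $x$, weighted by a smooth radial kernel. It takes values in $[f_-,f_+]$. Near $\Gamma^\delta$ it is smooth, and depends continuously on $(\tau,f)$ in the $C^\infty$ topology.

Let $h^j$ solve \eqref{ob} on $D_j$, with density $A_\sigma f$ and boundary values $\min\{h_0+b_j,h_1\}$. By \eqref{bar} and Lemma \ref{obst}, $h_0\leq h^j\leq h_1$. Define
$$b_j^\sharp=h^i-h_0\ \text{ on }\partial D_j\cap D_i,\qquad b_j^\sharp=0\ \text{ on the rest of }\partial D_j.$$
The function $h^i-h_0$ vanishes outside $\Gamma^\delta$, and $\partial D_j\cap D_i\cap\Gamma^\delta$ is a compact subset of $D_i$. By convexity, $b_j^\sharp$ satisfies a Lipschitz bound independent of the unknowns. We use this bound to define $\mathcal{K}$. The map $b^\sharp$ is continuous on $\mathcal{K}$, so $\mathcal{G}=\{b^\sharp=b\}$ is closed.

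At a point of $\mathcal{G}$, the functions $h^i$ and $h^j$ agree on the boundary of $D_i\cap D_j$. By Lemma \ref{obst} they agree inside. So they define a smooth solution $h$ in the sense of Definition \ref{sol}, with density $A_\sigma f$ on $\Omega$. On $\mathcal{G}$ we can then put $\chi=\min\{1,(h-h_0)/\sigma\}$ and
$$\tau^\sharp_e=\ell_e-|p_a-p_b|,\qquad f^\sharp=\frac{\chi}{K\circ\mathcal{E}_\Delta\circ\zeta_\Delta}+(1-\chi)f_-\ \text{ in the interior of }T_\Delta,$$
with $f^\sharp=f_-$ elsewhere. By Lemma \ref{conv}(ii) and dominated convergence, $(\tau^\sharp,f^\sharp)$ is continuous on $\mathcal{G}$. By Dugundji's theorem \cite{Dug} it extends continuously to $\mathcal{K}$, with values in the same convex set.

The Schauder--Tychonoff theorem gives a fixed point of $(\tau^\sharp,f^\sharp,b^\sharp)$. It necessarily lies in $\mathcal{G}$. We thus obtain a parameter $\tau^\sigma$, a smooth solution $h_\sigma$ and a surface $X_\sigma:S_\sigma\to\R^3$. By \eqref{match}, its triangles $T^\sigma_\Delta$ have exactly the side lengths of the faces of $q(\tau^\sigma)$.

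\vspace{0.2cm}
\noindent{\it Step 2: the limit of the triangles.} Let $\sigma\to0$ along a sequence for which $\tau^\sigma\to\tau$ and $h_\sigma\to h$. Fix a face $\Delta$. By Lemma \ref{tri}, the regions $R_\sigma=\zeta^\sigma_\Delta(T^\sigma_\Delta)$ are bounded by the base and by uniformly Lipschitz radial graphs. So we may assume that they converge to a region $R$.

Consider points $x_\sigma\in T_\Delta^\sigma$ whose coordinates converge to an interior point of $R$. They stay at a definite distance from the sides. By Lemma \ref{conv}(i), for small $\sigma$ we have $\chi=1$ on the $\sigma$-disk around $x_\sigma$, and the $d_\sigma$-diameter of this disk tends to $0$. The curvature of $X_\sigma$ is $1/A_\sigma f^\sharp$. It follows that, in the coordinates $\zeta^\sigma_\Delta$, this curvature converges to $K\circ\mathcal{E}_\Delta$ locally uniformly in the interior of $R$.

Write the metric of $T^\sigma_\Delta$ as $dr^2+J_\sigma^2d\varphi^2$, and write $\mathcal{E}_\Delta^*g=dr^2+J^2d\varphi^2$. The curvatures are uniformly bounded, so \eqref{jac} gives $J_\sigma/J\to1$ and $\partial_rJ_\sigma-\partial_rJ\to0$. For each $\eta>0$, this convergence is uniform on $R_\sigma\cap\{\eta\leq\varphi\leq\pi-\eta\}$. We can therefore pass to the limit in the integral form of \eqref{geo}. The two sides of $R$ other than the base are geodesics of $\mathcal{E}_\Delta^*g$, with the same lengths as the corresponding sides of $R_\Delta$.

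We claim that $R=R_\Delta$. Both triangles have the same base, and their other sides are $O(\kappa)$-close by Lemma \ref{tri}. Let $y$ be the third vertex of $q(\Delta)$. From each end of the base, consider the geodesics of $M$ with directions close to that of the side going to $y$. They foliate a ball around $y$ whose radius depends only on $\Lambda$. Their lengths define two functions on this ball, with unit gradients and, by comparison, with Hessians bounded by $C$. At $y$ the angle between the gradients is bounded away from $0$ and $\pi$. So the two functions are coordinates on a ball of radius $c(\Lambda)$. For small $\kappa$ this ball contains the third vertex of $R$, which has the same coordinates as $y$. The claim follows.

\vspace{0.2cm}
\noindent{\it Step 3: the immersion.} Consider the map that multiplies $r$ by $1-C\eta$ and truncates $\varphi$ to $[\eta,\pi-\eta]$. It moves points by $O(\eta)$, and it increases lengths for none of the above metrics. For small $\sigma$, it sends $R$ and $R_\sigma$ into a part of $R\cap R_\sigma$ on which the metrics converge uniformly. Hence the distances in $T_\Delta^\sigma$ converge to those in $q(\Delta)$. That is, the normal coordinates, followed by a slight radial contraction, give maps $\Psi_\sigma:q(\Delta)\to T^\sigma_\Delta$ that change distances by $o(1)$ and have $o(1)$-dense image. By Step 2, they match the arclength parametrizations of the sides up to $o(1)$.

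So the maps $X_\sigma\circ\Psi_\sigma$ subconverge uniformly to a short map $\psi:M\to\R^3$, with $\psi(q_v)=p_v$. Let $x\in M$ not be a vertex. A small ball $B$ around $x$ meets at most two faces. The distance between points of $B$ in different faces is computed by minimizing over the common side, and the same holds in $S_\sigma$. Hence $\Psi_\sigma$ is, up to $o(1)$, an isometry from $B$ onto the ball of the same radius around $\Psi_\sigma(x)$.

By Lemma \ref{conv}(i), after shrinking $B$ and passing to a subsequence, these balls lie in graphs that converge in $C^1$ to a convex surface. Thus $\psi$ maps $B$ isometrically onto an open piece of a convex surface, endowed with its intrinsic metric. By Pogorelov's theorem this piece is smooth, and it is analytic if $g$ is. The isometry $\psi|_B$ then has the same regularity.
\end{proof}

\begin{remark}
\emph{In Step 1 one can fix $p$, take $f$ constant, and solve only $b^\sharp=b$. By Lemma \ref{proj}(i), this shows that every closed oriented triangulated surface in $\R^3$, convex or not, is a Hausdorff limit as $K\to0$ of closed surfaces of constant curvature $K>0$ that are singular only at its vertices.}
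\end{remark}

\section{The approximation of short maps}\label{sec:main}

We fix a cone metric $g$ of positive curvature on $M$.

\begin{defi}
An \emph{admissible frontal} is a smooth map $F:M\to\R^3$ together with a smooth map $n:M\to\S^2$ such that $\la dF,n\ra=0$, both maps are constant near each cone point, and $g_1=g-\la dF,dF\ra$ is positive definite.
\end{defi}
Constant maps are admissible. So are strictly short immersions when $Z=\emptyset$.

\begin{lem}\label{frontal}
Every short map $F:M\to\R^3$ is a uniform limit of admissible frontals.
\end{lem}
\begin{proof}
Near each cone point, replace $r$ by a smooth non-decreasing function of $r$ that vanishes near $0$, is at most $r$, equals $r$ outside a small disk, and has derivative at most $1+\eta$. This defines a smooth $(1+\eta)$-Lipschitz map $G:M\to M$, close to the identity. After scaling $F$, composing with $G$ and smoothing, we may assume that $F$ is smooth, has Lipschitz constant less than $1$, and is constant on disks around the cone points.

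Choose a smooth metric $\tilde g\leq g$ on $M$ that equals $g$ outside these disks. Then $F$ is strictly short for $\lambda^2\tilde g$, for some $\lambda<1$. We use the Nash--Kuiper theorem in the form of \cite[Chapter 21]{ElMi}: a strictly short map into $\R^3$ from a closed orientable surface is a uniform limit of $C^1$ isometric immersions. After smoothing, we obtain an immersion $F'$ close to $F$, with Lipschitz constant less than $1$ for $g$. If $n'$ is its unit normal, then $(F'\circ G,\,n'\circ G)$ is admissible for small $\eta$.
\end{proof}

\subsection*{Polyhedra with adjustable edge lengths}

The next construction lifts circumcenters, as in \cite{BuZa}, and fills each of the resulting quadrilaterals with a single fold, in the spirit of \cite{Bre}. The perturbation of the sites follows an idea from \cite{BDG}. The additional property that we need is that the edge length equations have maximal rank, with uniform bounds.

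\begin{pro}\label{mesh}
Let $F$ be an admissible frontal. There are $\Lambda,\tau_0,C_0>0$ such that, for all small $s>0$, the metric $s^{-2}g$ admits families $q(\tau)$, $p(\tau)$ as in Theorem \ref{fix}, with at most $C_0s^{-2}$ vertices. Moreover, each face has a vertex $A$ with $p_A=F(q_A)/s$.
\end{pro}
\begin{proof}
We write $g$, $g_1$, $F$ for $s^{-2}g$, $s^{-2}g_1$, $F/s$. As $s\to0$, on balls of bounded radius and up to translations in $\R^3$, these data subconverge to one of the following \emph{flat models}:
\begin{enumerate}
\item[(a)] a plane on which $g$, $g_1$, $n$ are constant and $F$ is linear;
\item[(b)] a flat cone, with one of the cone angles of $g$, on which $g=g_1$ and $F$, $n$ are constant.
\end{enumerate}
The convergence is smooth away from the apex. Constants in this proof do not depend on $s$.

\vspace{0.2cm}
\noindent{\it Step 1: a Voronoi decomposition.} In this step distances refer to $g_1$. Fix a large $L$. Take as \emph{sites} the cone points, together with a maximal $1$-separated set in the complement of the open $L$-disks around them. The sites other than the cone points will be moved by at most $1/10$. For $0<c\leq1$, call a site \emph{$c$-nearest} to $x$ if its distance from $x$ exceeds the least one by at most $c$.

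In model (b), suppose that a point $x$, at distance $r$ from the apex, has a $c$-nearest site other than the apex. Then $r\geq L/2-1$. The distance from $x$ to that site is at most $(L-r)^++3$, and the site is at distance at least $L-1/10$ from the apex. By the law of cosines, their angular distance is $O(L^{-1/2})$. So, for large $L$, the point $x$ and all its $c$-nearest sites lie in a narrow Euclidean sector. The computations below can thus be done in a plane in both models.

We can arrange that no point has four $c$-nearest sites, for some fixed $c>0$. To do so, treat the sites one at a time, starting with the cone points, which are not moved. Four $c$-nearest sites lie within $c$ of a circle of radius at most $L+3$, and they are pairwise at least $4/5$ apart. Any three of them determine this circle up to $O(c)$. So, once $s$ is small, each new site must only avoid the $O(c)$-neighborhoods of a bounded number of circles. For small $c$ this is possible within a disk of radius $1/10$.

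In every flat limit, therefore, exactly three Voronoi cells meet at each vertex, and the Voronoi edges have length bounded below. These configurations are transversal and form a compact family. So, for small $s$, the Voronoi cells in $(M,g_1)$ form a polygonal decomposition of $M$ that is locally a small perturbation of a flat one. Let $\cT$ be its barycentric subdivision, as an abstract triangulation. Each face has as vertices a site $A$, a Voronoi vertex $O$, and a vertex $P$ corresponding to a Voronoi edge. There are $O(s^{-2})$ vertices. We put $q_A=A$ and $p_A=F(A)$.

\vspace{0.2cm}
\noindent{\it Step 2: the vertices $O$.} We work in a flat model, with $\tau=0$, and write $|\cdot|_g$ and $|\cdot|_1$ for the norms of $g$ and $g_1$. We look for $q_O$ and for $p_O=F(q_O)+t\,n$. For each of the three sites $A$ adjacent to $O$,
$$|q_O-A|_g^2-|p_O-p_A|^2=|q_O-A|_1^2-t^2.$$
These three expressions vanish when $q_O$ is the Voronoi vertex $O$ and $t=|O-A|_1$. Their differentials with respect to $(q_O,t)$ are independent, because the three sites are not collinear.

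\vspace{0.2cm}
\noindent{\it Step 3: the vertices $P$.} Let $OO'$ be the Voronoi edge between the sites $A$ and $B$. Normalize $A=0$ and $p_A=0$. Let $z(t)$ parametrize the line $OO'$ by $g$-arclength, with $z(0)=O$ and $z(l)=O'$. The point
$$Q(t)=F(z(t))+|z(t)|_1\,n$$
has distances $|z(t)-A|_g$ and $|z(t)-B|_g$ from $p_A$ and $p_B$. Also $Q(0)=p_O$ and $Q(l)=p_{O'}$. Since the line misses $A$,
\begin{equation}\label{slack}
|p_O-p_{O'}|^2=|F(O-O')|^2+(|O|_1-|O'|_1)^2<l^2.
\end{equation}
Write $\R^3=\C\times\R$, where the axis $\{0\}\times\R$ contains $p_B$ and is orthogonal to $n$. Put $Q=(w,y)$. Then $y(t)$ is affine, and $|w|^2=|z|_g^2-y^2$ is a quadratic polynomial that is at least $|z|_1^2$. Hence
$$|w(t)|^2=\alpha^2\big(\beta^2+(t-t_0)^2\big),\qquad\alpha,\beta>0,\qquad\alpha^2+(y')^2=1.$$
For any real $\phi$, the curves $t\mapsto\big(\alpha e^{i\phi}(\beta\pm i(t-t_0)),\,y(t)\big)$ are unit speed straight lines. Their points have the same distances from $p_A$ and $p_B$ as $Q(t)$. Take the line with sign $+$ that passes through $p_O$ at $t=0$, and the line with sign $-$ that passes through $p_{O'}$ at $t=l$.

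Let $\omega(t)=\arctan((t-t_0)/\beta)$ and $\omega_0=\arg(w(l)/w(0))\in(-\pi,\pi]$. The two lines meet at parameter $t$ if
\begin{equation}\label{meet}
2\omega(t)=\omega(0)+\omega(l)+\omega_0.
\end{equation}
The point of the first line with parameter $l$ is at distance $l$ from $p_O$, and it differs from $p_{O'}$ by a rotation about the axis. Its angular separation from $p_O$ is $\omega(l)-\omega(0)\in(0,\pi)$. So \eqref{slack} gives $|\omega_0|<\omega(l)-\omega(0)$, and \eqref{meet} has a unique solution $t\in(0,l)$. Let $q_P=z(t)$, and let $p_P$ be the common point of the two lines. Then \eqref{match} holds with $\tau=0$ for the four edges at $P$.

We check that these four equations have independent differentials with respect to $(q_P,p_P)$. Equip $\R^2\times\R^3$ with the quadratic form $|\cdot|_g^2-|\cdot|^2$. Up to non-zero factors, the differentials are dual to the null vectors
$$W_Y=(q_Y-q_P,\ p_Y-p_P),\qquad Y\in\{A,B,O,O'\}.$$
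By Step 2, $W_Y-W_{Y'}$ is null when $Y\in\{A,B\}$ and $Y'\in\{O,O'\}$. So such $W_Y$ and $W_{Y'}$ are orthogonal. On the other hand, $W_A-W_B$ has square $|A-B|_1^2>0$, and $W_O-W_{O'}$ has positive square by \eqref{slack}. Thus the Gram matrix consists of two non-singular $2\times2$ blocks, and the four vectors are independent.

\vspace{0.2cm}
\noindent{\it Step 4: perturbation.} Each edge of $\cT$ occurs in exactly one of the systems of Steps 2 and 3. Each system involves a bounded number of vertices, has maximal rank, and ranges over a compact family of flat configurations. We apply the implicit function theorem, first at every $O$ and then at every $P$, in the latter case on a complement of the kernel.

This gives $\tau_0>0$, independent of $s$, and solutions of \eqref{match} for all small $s$ and all $\tau\in[0,\tau_0]^E$. They are continuous in $\tau$ and uniformly close to the flat ones. In the flat models the triangles $AOP$ are uniformly non-degenerate and tile the Voronoi cells. So $q(\tau)$ is a geodesic realization of $\cT$, and $q(\tau)$, $p(\tau)$ satisfy the regularity bounds for a fixed $\Lambda$. Finally, choose $\theta_e\in[3\pi,5\pi]$ at $\tau=0$ and extend it by continuity. It remains in $[2\pi,6\pi]$ if $\tau_0$ is small.
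\end{proof}

\subsection*{The main theorems}

\begin{teo}\label{main}
Let $g$ be a cone metric of positive curvature on a closed oriented surface $M$, let $F:M\to\R^3$ be short, and let $\ep>0$. Then there is an isometric immersion with isolated singularities $\psi:(M,g)\to\R^3$ such that $|\psi-F|\leq\ep$. If $g$ is real analytic, so is $\psi$ outside its finite singular set.
\end{teo}
\begin{proof}
By Lemma \ref{frontal} we may assume that $F$ is an admissible frontal. The constants $\Lambda$ and $\tau_0$ of Proposition \ref{mesh} do not depend on $s$, while the curvature of $s^{-2}g$ tends uniformly to $0$. So Theorem \ref{fix} applies for small $s$. After scaling back, we obtain an isometric immersion with isolated singularities $\psi$ that agrees with $F$ at a vertex of each face. Both maps are short and the faces have diameter $O(s)$. Hence $|\psi-F|=O(s)$.
\end{proof}

\begin{teo}\label{count}
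Let $F$ be an admissible frontal, for instance a constant map. Let $\nu(\ep)$ be the least number of singular points of an isometric immersion with isolated singularities $\psi$ such that $|\psi-F|\leq\ep$. Then there is $C>0$ such that, for all small $\ep$,
$$C^{-1}\ep^{-2}\leq\nu(\ep)\leq C\ep^{-2}.$$
\end{teo}
\begin{proof}
The upper bound follows from the previous proof, with $s$ proportional to $\ep$.

For the lower bound, let $\lambda<1$ be the Lipschitz constant of $F$, and put $t=(1-\lambda)^2/2$. Suppose that the closed ball of radius $2\ep/\sqrt t$ around $x$ contains no singular point. On this ball, the function $|\psi-F|^2-t\,d_g(x,\cdot)^2$ has an interior maximum. Since $K>0$, the Hessian of $d_g(x,\cdot)^2$ is at most $2g$ in the barrier sense. Let $N$ and $II$ be the unit normal and the second fundamental form of $\psi$. At the maximum point,
$$\la d\psi-dF,d\psi-dF\ra+\la\psi-F,N\ra\,II-\la\psi-F,\nabla^2F\ra\leq t\,g.$$
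The first term is at least $2t\,g$. Hence $-\la\psi-F,N\ra\,II\geq(t-C\ep)g$. Taking determinants gives $\ep^2K\geq(t-C\ep)^2$, which is false for small $\ep$. So the balls of radius $2\ep/\sqrt t$ around the singular points cover $M$. Each of them has area $O(\ep^2)$, and the bound follows.
\end{proof}

\subsection*{Some consequences}

\begin{cor}\label{spherical}
Every metric of curvature $1$ with finitely many conical singularities on a closed oriented surface is the intrinsic metric of a closed immersed $K=1$ surface in $\R^3$ with finitely many isolated singularities. The surface can be chosen inside any given ball. Its non-removable singularities outside the given cone points are immersed conical singularities of angle $2\pi$.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to a constant map. By \cite{GHM}, an isolated singularity of finite area of a $K=1$ surface is removable, a branch point, or an immersed conical singularity. A branch point has angle at least $4\pi$, so it cannot occur where the metric is smooth.
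\end{proof}

\begin{cor}\label{boundary}
Every compact orientable smooth surface $(M_0,g)$ with boundary and with $K>0$ has a continuous map into $\R^3$ that is a smooth isometric immersion outside a finite set.
\end{cor}
\begin{proof}
By Theorem \ref{main}, it suffices to extend $g$ to a cone metric of positive curvature on the double of $M_0$. Start with any smooth extension $g'$. Cover the set where its curvature is non-positive by finitely many conformal disks $\{|z|<1/2\}$ with distinct centers, such that the disks $\{|z|\leq1\}$ miss $M_0$. On each of them take a radial function $w_i$ that is smooth and superharmonic for $z\neq0$, vanishes for $|z|\geq1$, and equals $\log|z|-|z|^2$ plus a constant for $|z|\leq1/2$. For large $\beta$, the metric $e^{2\beta\sum w_i}g'$ has positive curvature away from the centers.

Near a center this metric is $e^{2u}|dz|^2$, with $u-\beta\log|z|$ smooth. Put $\alpha=\beta+2$, and consider the spherical cone metric $e^{2v}|dz|^2$ given by
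$$e^v=\frac{2\alpha c|z|^{\alpha-1}}{1+c^2|z|^{2\alpha}}.$$
We have $v<u$ near $0$, and $v>u$ on the circle $|z|=c^{-1/\alpha}$ if $c$ is large. Inside this circle, replace $u$ by a regularized minimum of $u$ and $v$. The new function is strictly superharmonic for $z\neq0$, and so defines the required extension.
\end{proof}

\begin{remark}
\emph{Orientability is necessary in Theorem \ref{main}, because the second fundamental form is definite. Also, $K>0$ cannot be weakened to $K\geq0$. Indeed, consider an isometric immersion with isolated singularities of a flat torus. The ruling through a non-planar point is mapped to a straight line, so it must end at singular points in both directions. There are only countably many such segments, while the set of non-planar points is open. Hence the image lies in a plane. The map then extends to a local isometry from the torus into the plane, which is impossible.}
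\end{remark}

\subsection*{Open problems}

\noindent{\bf Problem 1.} What is the least number of additional singular points needed to realize a given spherical cone metric in $\R^3$? Is it bounded in terms of the genus and the cone angles?

\vspace{0.3cm}

Theorem \ref{count} determines the order of this number when the surface is confined to a small ball. Without that constraint, our bound depends on the geometry of the metric.

\vspace{0.3cm}

\noindent{\bf Problem 2.} Which metrics whose curvature changes sign admit isometric immersions into $\R^3$ with isolated singularities?

\vspace{0.3cm}

The spirals of Section \ref{sec:poly} are pinched at both ends of an edge. By the maximum principle this cannot happen for a saddle surface, so regions of negative curvature would need a different local model.

\end{document}
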